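\documentclass{amsart}
\usepackage{amsmath, amsfonts, amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\begin{document}
\title[The maximal flat Radon transform of symmetric forms]
{On the kernel of the maximal flat Radon transform for symmetric forms,
and Guillemin rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $M$ be a Riemannian globally symmetric space of compact type. We determine
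the kernel of the maximal flat Radon transform on symmetric $p$-forms for
$p\leq2$; the case $p=0$ is a theorem of Grinberg and Jackson. It follows that
$M$ is Guillemin rigid if and only if it is irreducible, equals its adjoint
form, and has restricted root system other than $A_r$, $r\geq2$. Our description
of the kernel fails for $p=3$. We also determine, in every degree, the kernel of
the X-ray transform on every adjoint space.
\end{abstract}
\maketitle

\section{Introduction}

Funk found that the integrals of a function on $S^2$ along great circles detect
its even part and nothing more (\cite{funk}). On a symmetric space $M$ of
compact type, the part of the great circles is played by the maximal flat tori,
and the part of $\mathbb{RP}^2$ by the adjoint form $\ad(M)$, the smallest
symmetric space covered by $M$. Grinberg and Jackson (\cite{gj}) proved the
corresponding theorem: a function has integral zero on every maximal flat
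exactly when it is orthogonal to the functions coming from $\ad(M)$.

The geometric interest of this transform lies in its extension to symmetric
$p$-forms, where one evaluates the form on a parallel vector field of the flat
before integrating. Guillemin (\cite{gui}) showed that the first variation of an
isospectral deformation of the metric is a two-form in the kernel. The space $M$
is called \emph{Guillemin rigid} if the only two-forms in the kernel are the Lie
derivatives of the metric. Such a space is spectrally rigid to first order.

Gasqui and Goldschmidt have studied this property one family at a time. They
settled it for the Grassmannians in \cite{gg04}. They later discovered
irreducible adjoint spaces that are not rigid, among them the adjoint forms of
$SU(n)/SO(n)$, $n\geq3$ (\cite{gg07a,gg07b}), where the extra elements of the
kernel are obtained by contracting an invariant cubic form with the gradient of
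a function. They have also examined quotients of the special unitary groups,
with a detailed treatment in rank two (\cite{gg10}), and we claim no priority
for the adjoint forms of $SU(3)$ and $SU(3)/SO(3)$. We know of no earlier
determination of the kernel on one-forms or two-forms for general $M$.

Here we carry out that determination. The deformations of Gasqui and Goldschmidt
and the Lie derivatives of the metric have a common source. An invariant
polynomial $P$ on the tangent space generates a Hamiltonian flow that moves along
the flats, so the transform annihilates every derivative $D_Pu$ along this flow.
We prove that \emph{for $p\leq2$ the kernel is the direct sum of the forms
orthogonal to all pullbacks from $\ad(M)$ and the pullbacks of sums of such
derivatives} (Theorem~\ref{thm:main}). For $p=0$ there are no derivatives and
this is the theorem of \cite{gj}. On an irreducible adjoint space, the one-forms
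in the kernel are exact, and the two-forms in the kernel are Lie derivatives of
the metric, except on the adjoint forms of
\begin{equation}\label{eq:list}
SU(n)/SO(n),\quad SU(n),\quad SU(2n)/Sp(n)\quad(n\geq3),\qquad E_6/F_4.
\end{equation}
On these, the cubic construction accounts for everything else. This classifies
the Guillemin rigid spaces (Corollary~\ref{cor:rigid}).

One would like the same description for all $p$. It is false: we give a
counterexample of degree three on $SO(5)$ (Theorem~\ref{thm:three}), and we do
not determine the kernel for $p\geq3$ in rank two or more. What does hold in all
degrees is the analogous statement for closed geodesics. On any adjoint space, a
symmetric form whose integrals along closed geodesics vanish is a symmetrized
covariant derivative (Theorem~\ref{thm:xray}). In rank one the two transforms
agree, so the description holds for all $p$ on every projective space. This was
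known for $\mathbb{RP}^n$, and was proved for $\mathbb{CP}^n$ by Eastwood and
Goldschmidt (see \cite{eg} and its references).

Our induction along root strings develops the one in \cite[\S4]{gj}. Restriction
to well-understood totally geodesic subspaces, which we use once, is a standard
device in \cite{gg04,eg}. The kernel of the symmetrized covariant derivative, as
opposed to its image, has recently been studied through invariant theory by
Jentsch (\cite{jen}); we do not use his results.

Section~\ref{sec:prelim} sets up notation and states the results we borrow.
Section~\ref{sec:cov} translates the problem into one about equivariant
polynomial maps, and Section~\ref{sec:xray} solves it for closed geodesics.
Sections~\ref{sec:strings} and~\ref{sec:cubic} pass from flats to closed
geodesics, the latter for the spaces \eqref{eq:list}. Section~\ref{sec:three}
contains the counterexample, and Section~\ref{sec:main} the main theorem.

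\section{Preliminaries}\label{sec:prelim}

\subsection{Symmetric spaces and the adjoint form}

Write $M=G/K$, where $G$ is the identity component of the isometry group. Let
$\theta$ be the involution and $\lie g_0=\lie k_0\oplus\lie p_0$ its eigenspace
decomposition. Let $\lie a_0\subseteq\lie p_0$ be maximal abelian, of dimension
$r$, and put $A=\exp\lie a_0$. Omitting the subscript $0$ denotes
complexification. The adjoint form is $\ad(M)=G/K_Z$, where $K_Z$ is the set of
$g$ with $\theta(g)^{-1}g$ central. By \cite[Lemma~5.1]{gj}, $K_Z=\Gamma K$,
where $\Gamma$ is the finite group of $a\in A$ with $a^2$ central. We say that
$M$ is \emph{adjoint} if $M=\ad(M)$. Then $G$ has trivial center, $K=G^\theta$,
and $M$ is a product of irreducible adjoint spaces.

Let $R\subset\lie a^*$ be the system of indivisible restricted roots, $Q=\Z R$
its root lattice, and $W$ its Weyl group. Fix a set of simple roots. Let $C$ be
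the centralizer of $\lie a$ in $K$. The algebra
$J=\C[\lie p]^K\simeq\C[\lie a]^W$ is polynomial on real homogeneous generators
$P_1,\dots,P_r$, of degrees $d_i\geq2$. We write $J_+$ for the ideal they
generate. For $P\in J$, the gradient $\nabla P:\lie p\to\lie p$ is equivariant
and maps $\lie a$ into $\lie a$.

If $M$ is irreducible, exactly one generator is quadratic. There is a cubic
generator if and only if $R=A_r$ with $r\geq2$, and then there is only one. In
this case we say that $M$ has \emph{type $A$}. The adjoint spaces of type $A$ are
the adjoint forms of the spaces \eqref{eq:list}.

\subsection{Symmetric forms and the torus transform}

Let $\cS^p=\cS^p(M)$ be the space of smooth complex symmetric $p$-forms, with
$\cS^p=0$ for $p<0$. We view its elements as functions $h(g,x)$ on
$G\times\lie p$, homogeneous polynomials of degree $p$ in $x$, with
$h(gk,x)=h(g,kx)$ for $k\in K$. The maximal flat Radon transform, or \emph{torus
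transform}, is
\[
(\tau h)(g,x)=\int_A h(ga,x)\,da\qquad(g\in G,\ x\in\lie a_0).
\]
For real $P\in J$ and $x\in\lie p_0$ put
\[
(D_Ph)(g,x)=\frac{d}{dt}\Big|_{t=0}h\bigl(g\exp(t\nabla P(x)),x\bigr),
\]
and extend complex linearly in $P$. This first-order operator is differentiation
along the Hamiltonian flow of $P$. For $P=|x|^2/2$ it is the symmetrized
covariant derivative, which we denote by $D$. Thus $D\cS^0$ consists of the exact
one-forms and $D\cS^1$ of the Lie derivatives of the metric. Define
\[
\cE^p(M)=\sum_{i=1}^rD_{P_i}\cS^{p+1-d_i}(M).
\]
By the chain rule this does not depend on the choice of generators. Since
$\nabla P(\lie a)\subseteq\lie a$, we have $\cE^p(M)\subseteq\ker\tau$.

\subsection{Invariant theory}

In this subsection $M$ is adjoint, so that $K_\C=G_\C^\theta$. A superscript
denotes a centralizer or a space of invariants. We use three published results.

\smallskip\noindent\textbf{(KR)} (Kostant and Rallis, \cite{kr}.) The ring
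$\C[\lie p]$ is free over $J$. Every semisimple element of $\lie p$ is
$K_\C$-conjugate into $\lie a$, and $K_\C\lie a$ is dense in $\lie p$. The fiber
of $\lie p\to\operatorname{Spec}J$ through a regular $x\in\lie a$ is the reduced
orbit $K_\C/C_\C$. There is a $\theta$-stable subalgebra isomorphic to
$\lie{sl}_2$, with standard basis $e_+,h_0,e_-$, such that $h_0\in\lie a$ takes
the value $2$ on every simple root and $e_+$ is a sum of non-zero vectors, one in
each simple root space. It contains a nilpotent $e\in\lie p$ such that
$J_+\C[\lie p]$ is the ideal of polynomials vanishing on $K_\C e$, and the
$\nabla P_i(e)$ form a basis of $\lie p^e$.

\smallskip\noindent\textbf{(BK)} (Borho and Kraft \cite{bk}; see also
\cite{mcg}. The principal case is due to Kostant.) Let $S$ be a connected
complex semisimple group, and let $(e,h,f)$ be an $\lie{sl}_2$-triple for which
$\ad h$ has even eigenvalues. Then $\dim V^{S^e}=\dim V^{S^h}$ for every
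finite-dimensional $S$-module $V$.

\smallskip\noindent\textbf{(CH)} (Cartan and Helgason,
\cite[Theorem~V.4.1]{hel}.) Suppose an irreducible $G$-module $V$ contains a
non-zero $C$-fixed $\lie a$-weight vector $u$ killed by the simple restricted
root spaces. Then $u$ spans the highest $\lie a$-weight space, and $V$ has a
$K$-fixed vector with non-zero component in $\C u$. (Here $K$ may be
disconnected, but $K=K_0C$.)

\smallskip
We shall use the following elementary fact twice.

\begin{lem}\label{lem:free}
Let $\varphi:E\to E'$ be a homogeneous map of finitely generated graded free
modules over a positively graded polynomial ring. If the kernel of $\varphi$ on
the fiber at the origin has dimension at most that of its kernel on the generic
fiber, then the cokernel of $\varphi$ is free.
\end{lem}

\begin{proof}
Choose homogeneous elements of $\varphi(E)$ that reduce at the origin to a basis
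of the image. They belong to a basis of $E'$, so they span a summand $E''$, whose
rank is at least that of $\varphi(E)$. Then $\varphi(E)/E''$ is a torsion
submodule of the free module $E'/E''$, and so is zero.
\end{proof}

\section{Properties of the torus transform}\label{sec:cov}

We first dispose of coverings. Let $\pi:M\to\ad(M)$ be the covering map.

\begin{lem}\label{lem:cover}
For every $p$, the kernel of $\tau$ on $\cS^p(M)$ is the direct sum of the
orthogonal complement of $\pi^*\cS^p(\ad(M))$ and the pullback of the kernel of
the torus transform of $\ad(M)$.
\end{lem}

\begin{proof}
Since $K_Z=\Gamma K$, the orthogonal projection onto the pullbacks sends $h$ to
$|\Gamma|^{-1}\sum_{\gamma\in\Gamma}h(g\gamma,\gamma^{-1}x)$. As
$\Gamma\subset A$, this form has the same transform as $h$. The transform of a
pullback is the pullback of the transform.
\end{proof}

\emph{From now until Section~\ref{sec:main}, $M$ is adjoint.} Fix an irreducible
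$G$-module $V$, with $\lie a$-weight spaces $V_\mu$, and let
\[
\cV=\bigoplus_p\cV_p=(\C[\lie p]\otimes V)^K
\]
be the graded $J$-module of equivariant polynomial maps $F:\lie p\to V$. By the
Peter--Weyl theorem, the forms $h(g,x)=\phi(gF(x))$, with $\phi\in V^*$ and
$F\in\cV_p$, span the isotypic component $V^*\otimes\cV_p$ of $\cS^p$. The
operators $D_P$ act on the second factor by
\[
(D_PF)(x)=\nabla P(x)\cdot F(x),\qquad (DF)(x)=x\cdot F(x).
\]

For $x\in\lie a$, the vector $F(x)$ is fixed by $C$, which contains every element
of order two in $A$. The character lattice of $A$ is $Q$, so the weights
occurring in $F(x)$ lie in $2Q$.

\begin{defn}
For $w\in V$ and $\nu\in Q$, let $w_\nu$ be the component of $w$ in $V_{2\nu}$.
Let $F_\nu:\lie a\to V_{2\nu}$ be the map $x\mapsto F(x)_\nu$, and let
$\bar F_\nu$ be its restriction to $\ker\nu$. We write $\bar F=0$ if
$\bar F_\nu=0$ for all $\nu$. (Note that $\bar F_0=F_0$.)
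\end{defn}

\begin{lem}\label{lem:dict}
The transform $\tau$ annihilates $V^*\otimes F$ if and only if $F_0=0$. If
$p\geq1$ and the forms in $V^*\otimes F$ have integral zero along all closed
geodesics, then $\bar F=0$.
\end{lem}

\begin{proof}
We have $\tau h(g,x)=\phi(gF_0(x))$. If $x\in\lie a_0$ and $\exp x=1$, then
\[
\int_0^1h(g\exp tx,x)\,dt=\sum_{\nu(x)=0}\phi(gF_\nu(x)).
\]
The $F_\nu(x)$ lie in distinct weight spaces, and the points $x$ with $\exp x=1$
and $\nu(x)=0$ are Zariski dense in $\ker\nu$.
\end{proof}

\section{Integrals along closed geodesics}\label{sec:xray}

We show in this section that $\bar F=0$ forces $F\in D\cV$, in any degree. By
(KR), $\cV$ is a free $J$-module of rank $\dim V^C$. Consider the $J$-linear map
\[
\mathbf D=(D_{P_1},\dots,D_{P_r}):\cV\to\cV^r.
\]

\begin{lem}\label{lem:split}
The cokernel of $\mathbf D$ is free.
\end{lem}

\begin{proof}
Evaluation at a regular $x\in\lie a$ identifies the corresponding fiber of $\cV$
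with $V^C$. The $\nabla P_i(x)$ span $\lie a$, so the kernel of $\mathbf D$ on
this fiber is $V^L$, where $L=C_\C A_\C=G_\C^{h_0}$.

By (KR), evaluation at $e$ embeds $\cV/J_+\cV$ in $V^{K_\C^e}$, and carries the
kernel of $\mathbf D$ to vectors killed by $\lie p^e$. We claim that such vectors
are fixed by $G_\C^e$. Since $\lie g^e=\lie k^e\oplus\lie p^e$, they are fixed by
its identity component. Every component of $G^e_\C$ contains an element $g$
centralizing the $\lie{sl}_2$ of (KR). Such a $g$ lies in $L$, say $g=ca$ with
$c\in C_\C$ and $a\in A_\C$. Then $a^2=\theta(g)^{-1}g$ centralizes $e_+$, so
every simple root is trivial on $a^2$. As $G_\C$ has trivial center, $a^2=1$ and
$g\in K_\C^e$. This proves the claim.

The element $e$ is conjugate to $e_+$, and $\ad h_0$ has even eigenvalues. So
(BK) gives $\dim V^{G_\C^e}=\dim V^L$, and Lemma~\ref{lem:free} applies.
\end{proof}

\begin{thm}\label{thm:divide}
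If $F\in\cV$ and $\bar F=0$, then $F\in D\cV$.
\end{thm}

\begin{proof}
Write the characteristic polynomial of $x\in\lie p$ on $V$ as
$T^{\dim V_0}(c+Tq(T))$, with $0\neq c\in J$ and $q\in J[T]$. Put $U=-q(D)F$.
Since $F_0=0$, restriction to $\lie a$ shows that $U_0=0$ and $DU=cF$. It is
enough to prove that $\mathbf DU\in c\cV^r$. Indeed, Lemma~\ref{lem:split} then
gives $\mathbf DU=c\,\mathbf DU'$ for some $U'\in\cV$, whence $F=DU'$.

Fix $P=P_i$ and consider the equivariant rational map $\Phi=D_PU/c$. On $\lie a$
we have $\Phi_0=0$ and
\begin{equation}\label{eq:phi}
\Phi_\nu(y)=\nu(\nabla P(y))\,F_\nu(y)/\nu(y)\qquad(\nu\neq0).
\end{equation}
This is polynomial because $\bar F_\nu=0$.

Suppose $\Phi$ is not polynomial on $\lie p$, and write $\Phi=\Psi/b$ in lowest
terms. The set $\Omega$ where $b=0$ and $\Psi\neq0$ is $K_\C$-stable and has
codimension one. Consider the hyperplanes of $\lie a$ on which a root or a
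non-zero weight of $V$ vanishes. Since $\lie p\to\operatorname{Spec}J$ is flat,
the elements whose semisimple part is conjugate to a point on two of these
hyperplanes form a set of codimension at least two. So we can choose
$x\in\Omega$ whose semisimple part $s$ lies in $\lie a$, on at most one of them.
Put $\lie q=\lie p^s$, which contains $x$ and $\lie a$. We show that
$\Phi|_{\lie q}$ is regular at $x$. This gives $\Psi(x)=0$, a contradiction.

If no root vanishes at $s$, then $\lie q=\lie a$ and we are done. Otherwise
$s\in\ker\alpha$ for some $\alpha\in R$, and $\lie q$ is the centralizer of
$\ker\alpha$ in $\lie p$. Let $K'$ be the identity component of the centralizer
of $\ker\alpha$ in $K_\C$. Then $K'\lie a$ is dense in $\lie q$, and
$\C[\lie q]^{K'}\simeq\C[\lie a]^{s_\alpha}$. Hence the $s_\alpha$-invariant
polynomial $\alpha(\nabla P(y))/\alpha(y)$ extends to a $K'$-invariant polynomial
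$a$ on $\lie q$.

Write $V=V'\oplus V''$, where $V'$ is the sum of the weight spaces killed by
$\ker\alpha$ and $V''$ is the sum of the others. Both are stable under $K'$ and
$\lie q$. By \eqref{eq:phi}, the corresponding components satisfy
\[
\Phi'(y)=a(y)F'(y),\qquad y\cdot\Phi''(y)=\nabla P(y)\cdot F''(y)
\]
on $\lie a$, and therefore on $\lie q$. The eigenvalues of $x$ on $V''$ are those
of $s$, and are non-zero. So both components are regular at $x$.
\end{proof}

\begin{thm}\label{thm:xray}
Let $M$ be adjoint and $p\geq1$. A smooth symmetric $p$-form has integral zero
along every closed geodesic if and only if it lies in $D\cS^{p-1}$. In
particular, if $M$ has rank one, then $\ker\tau=\cE^p(M)$ for every $p\geq1$.
\end{thm}

\begin{proof}
The forms with vanishing integrals make up a closed $G$-stable subspace of
$\cS^p$ containing $D\cS^{p-1}$. Its $G$-finite elements are dense in it, and
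they lie in $D\cS^{p-1}$ by Lemma~\ref{lem:dict} and Theorem~\ref{thm:divide}.
The symbol of $D$ at a covector is multiplication by that covector. This is
injective, so $D\cS^{p-1}$ is closed.
\end{proof}

\section{Propagation along root strings}\label{sec:strings}

In this section and the next, $M$ is also irreducible. We ask when $F_0=0$
implies $\bar F=0$.

Let $\alpha\in R$ and $H=\alpha^\vee\in\lie a$. For $X\in\lie g_\alpha$ put
$X^-=-\theta X$. We call $X$ \emph{normalized} if $X\in\lie k_0+i\lie p_0$ and
$[X,X^-]=H$. Normalized vectors span $\lie g_\alpha$ and are permuted by $C$.
Given one, put
\[
Z=X-X^-\in\lie k,\qquad Y=X+X^-\in\lie p.
\]
Recall that $(X^-)^m$ is injective on $V_\mu$ when $\mu(H)\geq m$, and similarly
for $X$ with the opposite sign. A vector $w$ with weights in $2Q$ is killed by
$Z$ if and only if
\begin{equation}\label{eq:edge}
Xw_\nu=X^-w_{\nu+\alpha}\qquad\text{for all }\nu\in Q.
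\end{equation}
Call $\nu\in Q$ \emph{axial} if it is a multiple of a root; this includes
$\nu=0$.

\begin{lem}\label{lem:axial}
If $F_0=0$, then $\bar F_\nu=0$ for every axial $\nu$.
\end{lem}

\begin{proof}
For $y\in\ker\alpha$, the vector $F(y)$ is killed by $Z$. Starting from
$F_0(y)=0$, equation \eqref{eq:edge} gives $F_{k\alpha}(y)=0$ by induction on
$|k|$.
\end{proof}

Let $V^{(j)}$ be the sum of the eigenspaces of $Z$ for the eigenvalues $2im$,
where $m=-j,-j+2,\dots,j$. The elements $H\pm iY$ are eigenvectors of $\ad Z$
with eigenvalues $\pm2i$. So the representation theory of $\lie{sl}_2$ gives
\begin{equation}\label{eq:raise}
HV^{(j)}\subseteq V^{(j+1)},\qquad V^{(1)}=HV^{(0)}+YV^{(0)}.
\end{equation}

Let $\ell=\nu+\Z\alpha$ be a string in $Q$ not containing $0$. Let $V_\ell$ be
the sum of the $V_\mu$ with $\mu=2\nu$ on $\ker\alpha$; it is stable under $X$
and $X^-$. Put $\lie b=\ker\alpha\cap\ker\nu$, and choose $y_0\in\ker\alpha$ with
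$\nu(y_0)=1$. For $\mu\in\ell$, the hyperplane $\ker\mu$ consists of the points
$y+t(H-\mu(H)y_0)$ with $y\in\lie b$ and $t\in\C$.

\begin{lem}\label{lem:string}
Let $\Phi:\lie p\to V$ be polynomial and equivariant under $\exp(\R Z)$, and
suppose its values on $\lie a$ have weights in $2Q$.
\begin{enumerate}
\item There are vectors $\psi^j(y)\in V^{(j)}$, with weights in $2\ell$, such that
\[
\Phi_\mu\bigl(y+t(H-\mu(H)y_0)\bigr)=\sum_jt^j\,\psi^j(y)_\mu
\qquad(\mu\in\ell,\ y\in\lie b).
\]
\item If $n=\nu(H)\geq2$ and $\bar\Phi_{\nu-k\alpha}=0$ for $0<k<n$, then
$\bar\Phi_\nu$ is divisible by $\alpha^{n-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Write the projection of $\Phi(y+sy_0+tH)$ to $V_\ell$ as
$\sum s^at^bf_{ab}(y)$. Since $Z$ centralizes $y$ and $y_0$, equivariance gives
$f_{ab}(y)\in V^{(b)}$. As $H$ acts on $V_{2\mu}$ by $2\mu(H)$, we may take
$\psi^j=\sum_{a+b=j}(-H/2)^af_{ab}$. This proves (1), by \eqref{eq:raise}.

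For (2), let $j\leq n-2$. The vector $\psi^j(y)$ is killed by a monic polynomial
of degree $j+1$ in $Z$. The component of this equation of weight
$2\nu-(j+1)\alpha$ involves only the $\psi^j(y)_{\nu-k\alpha}$ with
$0\leq k\leq j+1$. These vanish for $k>0$, leaving
$(X^-)^{j+1}\psi^j(y)_\nu=0$. Hence $\psi^j(y)_\nu=0$. Finally, $\alpha=2t$ in
the coordinates of (1).
\end{proof}

For non-axial $\nu$, let $m(\nu)$ be the degree of the least common multiple of
the polynomials $(\alpha|_{\ker\nu})^{\nu(\alpha^\vee)-1}$, over the
$\alpha\in R$ with $\nu(\alpha^\vee)\geq2$. Two roots are proportional on
$\ker\nu$ exactly when they lie in a plane with $\nu$.

\begin{lem}\label{lem:roots}
We have $m(\nu)\geq2$, and $m(\nu)\geq3$ unless $M$ has type $A$.
\end{lem}

\begin{proof}
We may assume that $\nu$ is dominant and that $\nu(\alpha^\vee)\leq3$ for all
$\alpha$, since otherwise $m(\nu)\geq3$. In rank one there is nothing to prove.
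We use standard coordinates $\ve_i$.

For $A_r$, either some $\nu(\alpha^\vee)$ equals $3$, or $\nu$ has two entries
$1$ and two entries $-1$. In both cases $m(\nu)\geq2$. For $B_r$, we must have
$\nu=\ve_1+\dots+\ve_k$ with $k\geq3$, and we use the roots $\ve_1,\ve_2,\ve_3$.

For $C_r$ ($r\geq3$) and $D_r$ ($r\geq4$), we may take all $\nu_i\geq0$. Their sum
is even and $\nu_1+\nu_2\leq3$. If $\nu=(2,1,1,\dots)$, use $\ve_1+\ve_2$ and
$\ve_2+\ve_3$, which contribute $2$ and $1$. Otherwise $\nu=(1,1,1,1,\dots)$, or
$\nu=2\ve_1$ in $D_r$, and we use $\ve_1+\ve_j$ for $j=2,3,4$.

For $G_2$, a non-axial weight is regular, so it is at least $5$ on the highest
coroot. This case therefore does not occur.

For $F_4,E_6,E_7,E_8$, let $\vartheta=\sum m_i\alpha_i^\vee$ be the highest
coroot, and put $a_i=\nu(\alpha_i^\vee)$. No non-zero element of $Q$ is
minuscule, so $\nu(\vartheta)=\sum m_ia_i$ is $2$ or $3$. In the extended diagram
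of $R^\vee$, the extra node begins a path continuing through nodes $i,j,k$ with
$m_i=2$ and $m_j=3$. Here $m_k=4$, except in $E_6$, where there are two choices
of $k$, both with $m_k=2$. The elements
\[
\vartheta,\quad\vartheta-\alpha_i^\vee,\quad
\vartheta-\alpha_i^\vee-\alpha_j^\vee,\quad
\vartheta-\alpha_i^\vee-\alpha_j^\vee-\alpha_k^\vee
\]
are linearly independent coroots. If $\nu(\vartheta)=3$, then $a_i+a_j\leq1$, so
$\nu\geq2$ on the first three. One of the second and third is not coplanar with
$\nu$ and the first, so $m(\nu)\geq3$. If $\nu(\vartheta)=2$, then $a_j=0$; also
$a_i=0$, since the $i$th fundamental weight is axial; and we can choose $k$ with
$a_k=0$. Then $\nu=2$ on all four coroots. The four roots span a space of
dimension at least three on $\ker\nu$, so again $m(\nu)\geq3$.
\end{proof}

\begin{thm}\label{thm:propagate}
Let $F\in\cV_p$ with $F_0=0$. Suppose that $p\leq1$, or that $p=2$ and $M$ does
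not have type $A$. Then $\bar F=0$.
\end{thm}

\begin{proof}
Otherwise choose $\nu$ of least length with $\bar F_\nu\neq0$. By
Lemma~\ref{lem:axial}, it is not axial. For $0<k<\nu(\alpha^\vee)$, the weight
$\nu-k\alpha$ is shorter than $\nu$. So by Lemma~\ref{lem:string}, $\bar F_\nu$
is divisible by a polynomial of degree $m(\nu)$. But $m(\nu)>p$.
\end{proof}

\section{Spaces with a cubic invariant}\label{sec:cubic}

Now let $M$ have type $A$, and put $N=r+1\geq3$. We identify $\lie a$ with
$\{x\in\C^N\mid\sum x_i=0\}$, so that the roots are the $\ve_i-\ve_j$. Scale the
cubic generator $P$ so that
\[
2\nu(\nabla P(x))=\sigma_\nu(x):=\sum_i\nu_ix_i^2\qquad(x\in\lie a),
\]
and put $D'=D_P$. Then $(D'v)_\nu=\sigma_\nu v_\nu$ for $v\in V^K$.

Let $\bar\sigma_\nu$ be the restriction of $\sigma_\nu$ to $\ker\nu$. If
$\nu\neq0$ has $s$ non-zero entries, then $\bar\sigma_\nu$ has rank $s-2$. Indeed,
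$(1,\dots,1)$ is isotropic for the non-degenerate form $\sum\nu_ix_i^2$ in the $s$
relevant variables, and $\nu=0$ defines its orthogonal complement. Thus
$\bar\sigma_\nu=0$ exactly when $\nu$ is axial. The same rule gives the rank on a
subspace where some coordinates are equal, once the corresponding entries of
$\nu$ are added together.

Throughout this section, $F\in\cV_2$ and $F_0=0$. We shall find $v\in V^K$ with
$\overline{F-D'v}=0$. For a set $I$ of three indices, let $Q_I$ be the set of
elements of $Q$ supported on $I$.

\begin{lem}\label{lem:plane}
Let $I=\{i,j,l\}$, and let $X_1\in\lie g_{\ve_i-\ve_j}$ and
$X_2\in\lie g_{\ve_j-\ve_l}$ be normalized. There is a vector $w$ with weights in
$2Q_I$, killed by $Z_1$ and $Z_2$, such that $\bar F_\nu=\bar\sigma_\nu w_\nu$
for all $\nu\in Q_I$.
\end{lem}

\begin{proof}
By Serre's relations, $X_1,X_2,X_1^-,X_2^-$ generate a subalgebra
$\lie s\simeq\lie{sl}_3$, in which $X_1=E_{12}$, $X_2=E_{23}$, and $\theta$ is
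minus the transpose. The space $V'=\bigoplus_{\mu\in Q_I}V_\mu$ is a module for
$PGL_3$. Let $F'$ be the projection of $F$ to $V'$.

For $u\in\C^3$ put $q=u\cdot u$ and
$x(u)=uu^T-\frac q3\,\mathrm{Id}\in\lie s\cap\lie p$. Let $\mathcal W$ be the
graded free $\C[q]$-module of $SO_3$-equivariant polynomial maps $\C^3\to V'$.
Define $\delta:\mathcal W\to\mathcal W$ by $(\delta\Psi)(u)=x(u)\cdot\Psi(u)$.
Let $u_1,u_2,u_3$ be the standard basis of $\C^3$.

Evaluation at $u_3$ identifies $\mathcal W/(q-1)\mathcal W$ with $(V')^{SO_2}$.
The kernel of $\delta$ there consists of the vectors killed by the Cartan
subalgebra spanned by $Z_1$ and $x(u_3)$, so it has dimension $\dim V_0$. By
homogeneity the same holds whenever $q\neq0$.

Next let $u_0\neq0$ be isotropic. The matrix $n:u\mapsto u_0\times u$ lies in
$\lie{so}_3$, kills $u_0$, and is a principal nilpotent of $\lie{sl}_3$. Moreover
$x(u_0)=n^2$. Evaluation at $u_0$ embeds $\mathcal W/q\mathcal W$ in $V'$, and
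carries the kernel of $\delta$ to vectors killed by $n$ and $n^2$. These vectors
are fixed by the centralizer of $n$ in $PGL_3$, which is connected. By (BK), they
form a space of dimension $\dim V_0$. So the cokernel of $\delta$ is free, by
Lemma~\ref{lem:free}.

Fix $y\in\lie a$ annihilated by $Q_I$; it centralizes $\lie s$. Write
\[
F'(y+x(u))=\Phi^0(u)+\Phi^2(u)+\Phi^4(u),
\]
with $\Phi^d\in\mathcal W$ homogeneous of degree $d$. Note that $\Phi^4$ does not
depend on $y$. The line $y+\C x(u_3)$ lies in $\ker(\ve_i-\ve_j)$. So by
Lemma~\ref{lem:axial}, $\Phi^d(u_3)$ has no component in the kernel of the
semisimple operator $x(u_3)$. Hence the class of $\Phi^d$ in the cokernel of
$\delta$ is divisible by $q-1$. A homogeneous element of a graded free module
with this property is zero. Therefore
\[
\Phi^0=0,\qquad\Phi^2(u)=x(u)\,w^y,\qquad
\Phi^4(u)=x(u)\bigl(U(x(u))+qw'\bigr),
\]
where $w^y$ and $w'$ are $SO_3$-fixed and $U$ is linear.

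Let $(x^2)^\circ$ denote the trace-free part of the square of a matrix $x$. The
points $x(u_1),x(u_2),x(u_3)$ span three distinct lines of the plane
$\lie a\cap\lie s$, and each satisfies $x=3(x^2)^\circ$. A binary form of degree
at most two is determined by its values on three lines. Comparing homogeneous
parts, we obtain
\[
F'(y+x)=x\bigl(w^y+U(x)\bigr)+3(x^2)^\circ w'\qquad(x\in\lie a\cap\lie s).
\]
If $\nu\in Q_I$ and $\nu(x)=0$, this gives
$F_\nu(y+x)=6\sigma_\nu(x)w'_\nu=6\sigma_\nu(y+x)w'_\nu$. Take $w=6w'$. Its
weights lie in $2Q_I$ because $SO_3$ contains the diagonal involutions of $PGL_3$.
\end{proof}

\begin{lem}\label{lem:good}
Let $X\in\lie g_\alpha$ be normalized, and let $\ell$ be an $\alpha$-string not
containing $0$. There is a vector $z$ with weights in $2\ell$, killed by $Z$,
such that $\bar F_\mu=\bar\sigma_\mu z_\mu$ for each $\mu\in\ell$ with
$\bar F_\mu\in\bar\sigma_\mu V$.
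\end{lem}

\begin{proof}
Say $\alpha=\ve_1-\ve_2$. The vector $\zeta=(\mu_1+\mu_2,\mu_3,\dots,\mu_N)$ is
non-zero and independent of $\mu\in\ell$. We use the notation of
Lemma~\ref{lem:string}, with $\Phi=F$.

If $\zeta$ has at least three non-zero entries, there is $y\in\lie b$ with
$\sigma_\mu(y)=1$ for all $\mu\in\ell$, and we take $z=\psi^0(y)$. If $\zeta$ has
two non-zero entries and the first entry is one of them, then $\ell$ lies in some
$Q_I$, and Lemma~\ref{lem:plane} applies.

In the remaining case we may assume that $\ell$ consists of the
$\mu=a\alpha+b(\ve_3-\ve_4)$, with $b\neq0$ fixed. On $\ker\mu$ we have
\[
\sigma_\mu(x)=a(x_1-x_2)(x_1+x_2-x_3-x_4).
\]
Take $y_0$ proportional to $\ve_3-\ve_4$, and take $y\in\lie b$ with
$y_1+y_2-y_3-y_4=1$. In the coordinates of Lemma~\ref{lem:string},
$\bar\sigma_\mu=2at$ along the line through $y$.

By \eqref{eq:raise}, $\psi^1(y)=Hz'+Yz''$, with $z',z''\in V_\ell$ killed by $Z$.
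The eigenvalues of $H$ occurring in $\psi^1(y)$ lie in $4\Z$, and $Y$ and $Z$ shift
eigenvalues by $\pm2$. So we may take those of $z'$ in $4\Z$ and those of $z''$ in
$4\Z+2$. Let $z''_{[k]}$ be the component of eigenvalue $k$. The point $a=0$ of
$\ell$ is axial, so Lemma~\ref{lem:axial} gives $Xz''_{[-2]}+X^-z''_{[2]}=0$. On
the other hand, $Zz''=0$ gives $Xz''_{[k]}=X^-z''_{[k+4]}$ for all $k$. Hence
$z''_{[\pm2]}=0$, and then $z''=0$. Thus $\psi^1(y)_\mu=4az'_\mu$, and $z=2z'$ has
the required property.
\end{proof}

\begin{lem}\label{lem:sigma}
For every $\nu\in Q$ we have $\bar F_\nu\in\bar\sigma_\nu V$.
\end{lem}

\begin{proof}
We use induction on the length of $\nu$. By Lemmas~\ref{lem:axial}
and~\ref{lem:plane}, we may assume that $\nu$ has at least four non-zero entries.
Let $f$ be the composite of $\bar F_\nu$ with a linear functional on $V$. We must
show that $f\in\C\bar\sigma_\nu$.

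Suppose $n=\nu(\alpha^\vee)\geq2$, and take $z$ from Lemma~\ref{lem:good}. By
induction, Lemma~\ref{lem:string}(2) applies to $\Phi(x)=F(x)-\nabla P(x)z$. So
there is a constant $c_\alpha$ with
\[
f\equiv c_\alpha\bar\sigma_\nu\pmod{\alpha^{n-1}}.
\]
If some $n\geq4$, we are done. Otherwise, up to order and overall sign, the
entries of $\nu$ lie in $\{2,1,0,-1\}$, and there are three cases.

If some entry is $2$, then $\nu$ has at least five non-zero entries, three of
which are $-1$. Take two roots $\alpha,\alpha'$ with $n=3$; they are independent
on $\ker\nu$. Since $\bar\sigma_\nu$ has rank at least three, it is not a
combination of their squares. Hence $c_\alpha=c_{\alpha'}$, and the quadratic
$f-c_\alpha\bar\sigma_\nu$ is divisible by $\alpha^2\alpha'^2$. So it is zero.

If $\nu=\sum_{i\leq k}(\ve_i-\ve_{k+i})$ with $k\geq3$, use the roots
$\ve_1-\ve_{k+j}$ for $j=1,2,3$. On the common kernel of any two,
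$\bar\sigma_\nu$ has rank $2k-4>0$. So the three constants agree, and
$f-c_\alpha\bar\sigma_\nu$ has three pairwise independent linear factors. Again
it is zero.

Finally let $\nu=\ve_1+\ve_2-\ve_3-\ve_4$. For $\alpha=\ve_1-\ve_3$ and
$\alpha=\ve_1-\ve_4$, the weight $\nu-\alpha$ is axial. Lemma~\ref{lem:string}(2),
applied to $F$ itself, shows that $f$ is a multiple of
$(x_1-x_3)(x_1-x_4)=\frac12\bar\sigma_\nu$.
\end{proof}

For non-axial $\nu$ we can now define $v_\nu\in V_{2\nu}$ by
$\bar F_\nu=\bar\sigma_\nu v_\nu$. These vectors are $C$-fixed and are permuted by
the normalizer of $\lie a$ in $K$. By Lemma~\ref{lem:good}, every normalized
$X\in\lie g_\alpha$ satisfies
\begin{equation}\label{eq:off}
Xv_\nu=X^-v_{\nu+\alpha}\qquad(\nu\text{ and }\nu+\alpha\text{ non-axial}).
\end{equation}

We need substitutes at certain axial weights. Let $\lambda=k(\ve_i-\ve_l)$ with
$k\geq2$, and let $I=\{i,j,l\}$. Put $\gamma_1=\ve_i-\ve_j$ and
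$\gamma_2=\ve_j-\ve_l$. The weights $\lambda\pm\gamma_a$ are non-axial, so the
component $u=w_\lambda$ of the vector in Lemma~\ref{lem:plane} satisfies
\begin{equation}\label{eq:on}
X_a^-u=X_av_{\lambda-\gamma_a},\qquad X_au=X_a^-v_{\lambda+\gamma_a}
\qquad(a=1,2).
\end{equation}
The first equation determines $u$, for either value of $a$. Hence $u$ depends
neither on $X_1$ nor on $X_2$, and \eqref{eq:on} holds for all normalized
$X_1,X_2$. We write $u=v^I_\lambda$. By uniqueness, $v^I_\lambda$ is $C$-fixed and
linear in $F$, and the normalizer of $\lie a$ permutes these vectors.

\begin{thm}\label{thm:cubic}
There is $v\in V^K$ with $\overline{F-D'v}=0$.
\end{thm}

\begin{proof}
Let $2\lambda$ be the highest $\lie a$-weight of $V$. Put $u(F)=v_\lambda$ if
$\lambda\in Q$ is non-axial, $u(F)=v_\lambda^{\{1,2,N\}}$ if
$\lambda=k(\ve_1-\ve_N)$ with an integer $k\geq2$, and $u(F)=0$ otherwise. We
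claim that $\bar F\neq0$ implies $u(F)\neq0$.

Choose a dominant non-axial $\nu$ of greatest length with $v_\nu\neq0$. By
\eqref{eq:off}, $v_\nu$ is killed by $\lie g_\gamma$ for each positive root
$\gamma$ such that $\nu+\gamma$ is non-axial. If it is killed by all simple root
spaces, then $\nu=\lambda$ and the claim holds.

Otherwise $Xv_\nu\neq0$ for some simple root $\alpha$ and normalized
$X\in\lie g_\alpha$. Then $\nu+\alpha=k\beta$ for a root $\beta\neq\pm\alpha$ and
an integer $k>0$. Since $(\nu+\alpha)(\alpha^\vee)\geq2$, we have $k\geq2$ and
$\beta(\alpha^\vee)=1$. Dominance of $\nu$ now forces $\beta=\ve_1-\ve_N$, and
$\alpha=\ve_1-\ve_2$ or $\alpha=\ve_{N-1}-\ve_N$.

In the first case $\nu=(k-1,1,0,\dots,0,-k)$, and $\alpha$ is the only positive
root whose sum with $\nu$ is axial. Put $u=v_{k\beta}^{\{1,2,N\}}$. By
\eqref{eq:on}, $X^-u=Xv_\nu\neq0$. Also $\lie g_\alpha u=0$, because
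$k\beta+\alpha$ is longer than $\nu$. If $X'$ lies in another simple root space
$\lie g_{\alpha'}$, then $X'$ commutes with $X^-$, and
\[
X^-X'u=X'Xv_\nu=XX'v_\nu+[X',X]v_\nu=0.
\]
As $X^-$ is injective on $V_{2k\beta+\alpha'}$, we get $X'u=0$. Hence
$k\beta=\lambda$ and $u(F)=u\neq0$. In the second case the same argument gives
$k\beta=\lambda$ and $v_\lambda^{\{1,N-1,N\}}\neq0$. A permutation fixing $\beta$
carries this vector to $u(F)$. This proves the claim.

Now suppose $\bar F\neq0$. Then $u(F)$ is a non-zero $C$-fixed vector of the
highest weight space. By (CH), that space is a line, and there is $v\in V^K$ with
$\lambda$-component $u(F)$. Equations \eqref{eq:edge} and \eqref{eq:on} show that
$u(D'v)$ is this component. So $u(F-D'v)=0$, and the claim applied to $F-D'v$
completes the proof.
\end{proof}

\section{Forms of degree three}\label{sec:three}

The restriction to degree at most two in the last two sections is necessary.

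\begin{thm}\label{thm:three}
On the irreducible adjoint space $M=SO(5)$, the kernel of $\tau$ on $\cS^3$ is
strictly larger than $\cE^3(M)$.
\end{thm}

\begin{proof}
Here $G=SO(5)\times SO(5)$, the subgroup $K$ is the diagonal,
$\lie p\simeq\lie{so}_5$, and $(d_1,d_2)=(2,4)$. We label representations of
$\lie{so}_5\simeq\lie{sp}_4$ by their symplectic highest weights $[a,b]$, so that
the adjoint representation is $[2,0]$. Let $V_1=[3,3]$, the space of harmonic
cubics on $\C^5$, and let $V_2=[4,0]\subset S^2\lie{so}_5$. Take
$V=V_1\otimes V_2$, so that $\cV_p=\Hom_K(S^p\lie p,V_1\otimes V_2)$. The
symplectic Pieri rule and the standard decompositions of symmetric powers give
\begin{align*}
V_1\otimes V_2&=[7,3]+[6,2]+[5,3]+[5,1]+[4,2]+[3,3]+[4,0]+[3,1],\\
S^2\lie p&=[4,0]+[2,2]+[1,1]+[0,0],\\
S^3\lie p&=[6,0]+[4,2]+[3,1]+2\,[2,0].
\end{align*}
(The total dimensions are $1050$, $55$ and $220$.) Thus $\cV_0=0$,
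$\dim\cV_2=1$ and $\dim\cV_3=2$. So $D_{P_1}\cV_2+D_{P_2}\cV_0$ is a proper
subspace of $\cV_3$.

It remains to show that $F_0=0$ for every $F\in\cV_3$. The values of $F_0$ lie in
$V_1^T\otimes V_2^T$, where $T=SO(2)\times SO(2)$ is the maximal torus. The
element $k=\operatorname{diag}(1,-1,1,-1,1)$ of $K$ acts by $-1$ on $\lie a$. It
fixes every $T$-invariant polynomial on $\C^5$, since these are generated by
$x_1^2+x_2^2$, $x_3^2+x_4^2$ and $x_5$. It also fixes $(S^2\lie{so}_5)^T$, which
is spanned by the symmetric square of the Cartan subalgebra and the products of
opposite root vectors. Hence $F_0(-x)=kF_0(x)=F_0(x)$. But $F_0$ is odd.
\end{proof}

\section{The main result}\label{sec:main}

\begin{thm}\label{thm:main}
Let $M$ be a Riemannian globally symmetric space of compact type, and let
$p\leq2$. The kernel of the torus transform on $\cS^p(M)$ is
\[
\bigl(\pi^*\cS^p(\ad(M))\bigr)^\perp\ \oplus\ \pi^*\cE^p(\ad(M)).
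\]
In particular, if $M$ is irreducible and adjoint, the kernel is $0$ on functions
and $D\cS^0$ on one-forms. On two-forms it is $D\cS^1+D'\cS^0$ if $M$ has type
$A$, and $D\cS^1$ otherwise.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:cover} we may assume that $M$ is adjoint. We must show that
$\ker\tau\subseteq\cE^p(M)$.

First let $M$ be irreducible. Lemma~\ref{lem:dict} and
Theorems~\ref{thm:propagate}, \ref{thm:cubic} and~\ref{thm:divide} show that the
$G$-finite elements of $\ker\tau$ lie in $\cE^p(M)$. They are dense in
$\ker\tau$, so it suffices to see that $\cE^p(M)$ is closed. This space is the
image of an operator $B$, which is either $D$ or, for $p=2$ in type $A$, the map
$(u,f)\mapsto Du+D'f$.

We check that $B$ has injective symbol. In the second case this means that, for
each real covector $\eta\neq0$, the quadratic $\eta(\nabla P(x))$ on $\lie p$ is
not divisible by $\eta(x)$. We may conjugate $\eta$ into $\lie a^*$. If it is not
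proportional to a root, the rank computation of Section~\ref{sec:cubic} gives
$\bar\sigma_\eta\neq0$. If $\eta=\ve_1-\ve_2$, take $H,Y,Z$ for the root
$\ve_2-\ve_3$. Then $Y$ is conjugate to $H$ under $\exp(\R Z)$, which fixes
$\nabla P(H)$. So $\eta(Y)=0$, while $2\eta(\nabla P(Y))=\sigma_\eta(H)=-1$.

It follows that $B^*B$ is elliptic and that $\cE^p(M)$ is closed. Moreover, if
$\mathcal G$ is the Green operator of $B^*B$, then $\Pi=B\mathcal GB^*$ is a
pseudodifferential projection onto $\cE^p(M)=\ker\tau$.

Now let $M=M_1\times\dots\times M_k$, with irreducible adjoint factors, and choose
the generators $P_i$ from the factors. The transform is the composite of the
partial transforms $\tau_j$, and it respects multidegree. So we may assume that
$h\in\ker\tau$ has degree $p_j\leq2$ in the $j$th factor. The operators $B_j$,
$\mathcal G_j$ and $\Pi_j$ act on smooth forms on $M$, with the other variables as
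parameters. Put $h'=\prod_j(1-\Pi_j)h$. Then $h-h'$ is a sum of terms in the
images of the $B_j$. Hence $h-h'\in\cE^p(M)$ and $\tau h'=0$. Each $\Pi_j$ kills
$h'$ and commutes with the other partial transforms, and $\tau_j$ is injective on
$\ker\Pi_j$. Removing the $\tau_j$ one at a time gives $h'=0$.
\end{proof}

Since $G$-finite vectors are dense, the kernel of $\tau$ on square-integrable
forms is the closure of the space in Theorem~\ref{thm:main}. For $p=0$ this is
the main theorem of \cite{gj}.

\begin{cor}\label{cor:rigid}
A Riemannian globally symmetric space of compact type is Guillemin rigid if and
only if it is irreducible, is adjoint, and is not the adjoint form of one of the
spaces \eqref{eq:list}.
\end{cor}

\begin{proof}
Sufficiency is contained in Theorem~\ref{thm:main}. If $M$ is not adjoint, the
functions orthogonal to all pullbacks form an infinite-dimensional space, and
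their products with the metric lie in $\ker\tau$. These products cannot all be Lie
derivatives of the metric, because the conformal vector fields of $M$ form a
finite-dimensional space.

Suppose $M$ is adjoint and rigid, and let $\Pi$ be the pseudodifferential
projection onto $D\cS^1$. For each generator $P_i$ of degree at most three,
$(1-\Pi)D_{P_i}=0$ on $\cS^{3-d_i}$. Taking symbols, $\eta(\nabla P_i(x))$ is
divisible by $\eta(x)$ for every real $\eta\neq0$. We have just seen that this
fails for the cubic generator in type $A$. If $M$ is reducible, it fails for the
quadratic generator of one factor, as soon as $\eta$ has non-zero components in
that factor and in another.
\end{proof}

Finally, we can measure the failure of rigidity on the exceptional list.

\begin{cor}
Let $M$ be adjoint of type $A$. Then $D'$ induces an isomorphism of
$C^\infty(M)/\mathcal F$ onto the quotient of $\ker\tau\cap\cS^2$ by the Lie
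derivatives of the metric. Here $\mathcal F$ is the finite-dimensional space
spanned by the constants and the irreducible summand of highest restricted weight
$2(\ve_1-\ve_N)$.
\end{cor}

\begin{proof}
The map is onto by Theorem~\ref{thm:main}. The space of $f$ with $D'f\in D\cS^1$
is closed and $G$-stable, so it suffices to consider $0\neq v\in V^K$. By
Theorem~\ref{thm:divide}, $D'v\in D\cV$ if and only if $v_\nu=0$ for all non-axial
$\nu$. Let $2\lambda$ be the highest weight, so that $v_\lambda\neq0$. The
condition holds if $\lambda$ is $0$ or $\ve_1-\ve_N$, since every element of $Q$
no longer than a root is axial. It fails if $\lambda$ is non-axial. It also fails
if $\lambda=k(\ve_1-\ve_N)$ with $k\geq2$, because \eqref{eq:edge} then gives
$v_{\lambda-\ve_1+\ve_2}\neq0$.
\end{proof}

\end{document}
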